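\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\def\a{\alpha}
\def\b{\beta}
\def\s{\sigma}
\def\r{\rho}
\def\l{\lambda}
\def\U{{\mathcal U}}
\def\L{{\mathcal L}}
\def\gr{{\rm gr}\,}
\def\ad{{\rm ad}\,}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Cor}{Corollary}[section]
\newtheorem{Rem}{Remark}[section]

\begin{document}
\title{The restricted Burnside problem for Moufang loops of arbitrary exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for all $m$ and $n$ there are only finitely many finite $m$-generated Moufang loops of exponent $n$. The proof rests on a study of modules over groups with triality and of their universal multiplicative envelope.
\end{abstract}

\section{An Introduction}

Moufang loops are related to groups as alternative algebras are related to associative ones. A loop is called Moufang if it satisfies the identity
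$$(xy)(zx)=(x(yz))x.$$
Any two elements of such a loop generate a group \cite{Bruck}, so it makes sense to speak of exponent $n$, that is, of the identity $x^n=1$. The standard nonassociative example is the loop of invertible octonions. By a theorem of M.~W.~Liebeck \cite{Lieb}, the finite simple nonassociative Moufang loops are the Paige loops, which come from octonions over finite fields.

The restricted Burnside problem asks whether the order of a finite $m$-generated group of exponent $n$ is bounded in terms of $m$ and $n$. P.~Hall and G.~Higman \cite{HH} reduced it, modulo facts on finite simple groups, to prime powers. A.~I.~Kostrikin \cite{Kos} solved it for primes, and E.~I.~Zel'manov \cite{Z1,Z2} for prime powers.

A.~N.~Grishkov conjectured that the answer is positive for Moufang loops as well. For commutative loops this follows from the Bruck--Slaby theorem \cite{Bruck}. Prime exponents were treated by Grishkov \cite{Gr1} ($p\ne3$) and G.~P.~Nagy \cite{Nagy} ($p=3$). A.~Grishkov, L.~Sabinina and E.~Zelmanov \cite{GSZ} settled the exponents $p^k$ with $p>3$ by means of Malcev algebras. This approach needs $p>3$: for $p=2,3$ the commutator of a loop no longer determines its associator.

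\smallskip
In the present paper the conjecture is proved for every exponent (Theorem \ref{main}). The main part is the solution for exponent $2^k$ in Section 4.

Our approach has parallels with the work of I.~Shestakov and M.~Trushina \cite{ShT} on alternative bimodules. They showed that a faithful irreducible bimodule is either associative or forces the algebra to be small. They also showed that the universal multiplicative envelope of the superalgebra $F1+Fx$ is a finite module over the polynomials in the square $R_x^2$. We use an analogue of the first idea for modules over groups with triality. It yields a reduction to $p$-groups (Section 3). For $p=2$ we give the squares a special weight in the universal envelope (Section 4). The envelope then splits into a part that is nilpotent for formal reasons and a part that behaves as it does for groups. The operators of the former imitate the quadratic operators of Jordan pairs \cite{Loos}; Jordan methods and sandwiches were applied to the group problem in \cite{Z1,Z2}. Section 5 deals with $p=3$, using the calculus of Lie algebras with triality from \cite{Gr2,GSZ}. As for groups, the final result depends on the classification of finite simple groups.

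\section{Definitions and known results}

\subsection{Groups with triality}

The facts in this subsection can be found in \cite{Doro,GZ,HN}. Let the group $S=\langle\s,\r\mid\s^2=\r^3=(\s\r)^2=1\rangle$ act on a group $G$. Then $G$ is a {\it group with triality} if $[g,\s][g,\s]^\r[g,\s]^{\r^2}=1$ for all $g\in G$. For $w$ in $M=M(G)=\{[g,\s]\mid g\in G\}$ we have $w^\s=w^{-1}$, and the elements $w,w^\r,w^{\r^2}$ commute. The set $M$ is a Moufang loop under
\begin{equation}\label{prod}
w\cdot y=w^{-\r}yw^{-\r^2}=y^{-\r^2}wy^{-\r},
\end{equation}
and powers in $M$ agree with powers in $G$. For a normal $S$-subgroup $N$ we have $M\cap N=M(N)$ and $M/M(N)=M(G/N)$.

We call $G$ {\it $m$-generated} if $G=\langle x_i,x_i^\r\mid i\le m\rangle$ with $x_i\in M$. In this case the $x_i$ generate the loop $M$. Every finite $m$-generated Moufang loop is $M(G)$ for a finite $m$-generated $G$.

Put $\hat G=G\rtimes S$. The conjugates of $\s$ in $\hat G$ are called {\it lines}. The set $D$ of lines is divided into three {\it colours} $D_1=M\s$, $D_2$, $D_3$ according to their images in $S$. Lines $a,b$ of different colours satisfy $(ab)^3=1$, and $G$ is a group with triality relative to $\langle a,b\rangle$. The triple $\{a,b,aba\}$ is called a {\it point}. A product of two lines of the same colour is conjugate to an element of $M$.

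Conjugation of the lines $y\s$ defines an action of $G$ on $M$. By (\ref{prod}), $w^\r$ acts as left multiplication by $w$, and $w^{\r^2}$ acts as right multiplication. Put
$$T_w=w^\r w^{-\r^2}=(w^2)^\r w,\qquad c(w,y)=[w^\r,y^{\r^2}].$$
The element $T_w$ commutes with $\s$. The element $c(w,y)$ fixes the subgroup $\langle w,y\rangle$ of $M$ pointwise, so it commutes with $\s$ and with $w$.

A normal set of $k$ involutions generates a group of order at most $2^k$ (Dicman's lemma). Hence
\begin{equation}\label{dic}
|G|\le 2^{3|M|}\quad\text{if } G=\langle M,M^\r\rangle.
\end{equation}

\subsection{Results of Burnside type}

\begin{Th}[\cite{HH,Z1,Z2}]\label{RBP}
The order of a finite $m$-generated group of exponent $n$ is bounded in terms of $m,n$.
\end{Th}

\begin{Th}[\cite{GSZ}]\label{thGSZ}
The same holds for Moufang loops if $n=p^k$, where $p>3$ is a prime.
\end{Th}

\begin{Th}[\cite{Z3}]\label{Zel}
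A finitely generated Lie algebra is nilpotent if it satisfies a polynomial identity and all commutators in the generators are ad-nilpotent.
\end{Th}

\begin{Th}[\cite{KZ}]\label{thKZ}
Let a Lie algebra $L$ be generated by finitely many elements $s$ such that $(\ad s)^2=0$ and $\ad s\,\ad y\,\ad s=0$ for all $y\in L$. Then $L$ is nilpotent.
\end{Th}

\subsection{Useful lemmas}

Let $\L$ be a Lie subalgebra of a unital associative algebra $A$. We call $s\in\L$ a {\it sandwich} if $s^2=0$ and $s\L s=0$.

\begin{Lem}\label{sand}
Finitely many sandwiches generate a nilpotent associative subalgebra.
\end{Lem}
\begin{proof}
Form the split null extension of $\L$ by the module $A$. The given sandwiches and the element $1\in A$ satisfy the hypothesis of Theorem \ref{thKZ}.
\end{proof}

\begin{Lem}\label{elim}
Let $A$ be a graded associative algebra generated by finitely many homogeneous elements of positive degree, and let $\mathfrak m$ be the Lie algebra they generate. Suppose that $\mathfrak m$ is spanned, modulo a graded ideal $\mathfrak i$, by finitely many homogeneous nilpotent elements $y_j$. If every finite subset of $\mathfrak i$ generates a nilpotent subalgebra of $A$, then $\dim A<\infty$.
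\end{Lem}
\begin{proof}
The ideal $\mathfrak i$ has finite codimension, so it is finitely generated as an ideal. By the Poincar\'e--Birkhoff--Witt theorem, $\mathfrak i/[\mathfrak i,\mathfrak i]$ is spanned by the images of its generators under ordered monomials in the nilpotent operators $\ad y_j$. Thus this space is finite dimensional, and $\mathfrak i$ is finitely generated as a Lie algebra. Therefore $\mathfrak i$ generates a finite dimensional associative algebra. Its products with the ordered monomials in the $y_j$, together with these monomials, span $A$.
\end{proof}

\section{Reduction to $p$-groups}

In this section $G$ is a finite $m$-generated group with triality, $M$ has exponent $n$, and ``bounded'' means bounded in terms of $m,n$. The group $\hat G$ is generated by the line $\s\r$ and the $m+1$ lines $\s,x_i\s$. Note that any intersection of normal subgroups of bounded index in $G$ has bounded index.

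\begin{Th}\label{red}
There are normal $S$-subgroups $F\le K$ of $G$ such that $F$ and $K/F$ are nilpotent and $|G:K|$ is bounded.
\end{Th}

The proof is an analysis of chief factors, which occupies three lemmas.

\begin{Lem}\label{impr}
Let $\hat G$ act on $W=\prod_{i\in\Omega}W_i$, permuting the factors transitively, with $|\Omega|>1$. Suppose that $W$ is an irreducible module or that the $W_i$ are nonabelian simple groups. If the triality identity holds on $W$ for every point, then $|G:C_G(W)|$ is bounded.
\end{Lem}
\begin{proof}
Fix $i\in\Omega$, and let $Z=Z(i)$ be the set of lines fixing $i$. Then $Z\ne D$. Take a point containing $a,b$, put $s=ab$, and apply the triality identity to $w\in W_i$. Comparing components, we see that the $\langle a,b\rangle$-orbit of $i$ is not regular, and that the point has one of three types:
\begin{itemize}
\item[(i)] all its lines are in $Z$;
\item[(ii)] exactly one of its lines is in $Z$, this line centralizes $W_i$, and the orbit has length 3;
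\item[(iii)] its lines send $i$ to the same $i'\neq i$, and $ww^sw^{s^2}=1$ for $w\in W_i$.
\end{itemize}
Since $Z\neq D$, every line of $Z$ lies on a point of type (ii), and so centralizes $W_i$.

{\it Case 1: $Z=\emptyset$.} All points have type (iii), so $|\Omega|=2$. Suppose that $W_i$ is a nonabelian simple group. The identity in (iii) remains true when $s$ is replaced by any element of $sW_i$. Applied to $w$ and $w^{-1}$, it shows that $w$ commutes with all conjugates of $w^s$, which is impossible.

So $W$ is a module, and $ab+ba=-1$ on $W$ for all lines $a,b$ of different colours. Let $a,a'$ have the same colour. Then $u=a-a'$ anticommutes with the lines of the other two colours, and hence with all lines. From $ua=-au$ we get $u^2=0$. Thus $\ker u$ is a nonzero submodule, so $u=0$ and $G$ acts trivially.

In the other cases we shall group the factors into 3 or 4 blocks so that
\begin{equation}\label{star}
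\text{each line interchanges two blocks and centralizes the others.}
\end{equation}

{\it Case 2: no point has type (iii).} Every point has an odd number of lines in $Z$. Hence, for $d\in D_1\setminus Z$, the set $Z(i^d)=Z^d$ is the symmetric difference of $Z$ and $D_2\cup D_3$; similarly for the other colours. So all the sets $Z(j)$ lie in a family of four sets. Every line belongs to two of them and interchanges the other two. A point of type (ii) shows that at least three of them occur. Grouping the $W_j$ according to $Z(j)$, we obtain (\ref{star}).

{\it Case 3: $Z\ne\emptyset$ and some point has type (iii).} Call $j\neq i$ a neighbour of $i$ if $D(j)=\{d\in D\mid i^d=j\}$ is nonempty. A point of type (ii) gives two neighbours, which are also neighbours of each other. Let $d\in D(j)$ and $e\in D(l)$ have different colours, where $j\ne l$. Their point has type (ii), so $d$ fixes $l$, and its third line fixes $i$ and interchanges $j,l$. One of the sets $D(j)$ contains lines of all colours; conjugating by such third lines, we see that they all do. Therefore each line of $D(j)$ fixes all neighbours other than $j$.

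Suppose that $j,l,l'$ are three neighbours. Choose $d\in D(j)$ and $e\in D(l)$ of one colour, and $e'\in D(l')$ of another. The lines $d$ and $ee'e$ have different colours, but they act on $\{i,j,l,l'\}$ as disjoint transpositions. This is impossible. So every index has exactly two neighbours, $|\Omega|=3$, and (\ref{star}) holds.

Now assume (\ref{star}). Let $B_{jl}$ be the set of maps from the $j$-th block to the $l$-th induced by lines. Conjugating one line by another gives $B_{jl}B_{lh}\subseteq B_{jh}$ for distinct $j,l,h$. In particular, all the $B_{jl}$ are nonempty. Moreover, $B_{jl}\subseteq B_{jh}B_{hl}$, and therefore
$$B_{jl}B_{lj}B_{jl}\subseteq B_{jh}B_{hl}B_{lj}B_{jl}\subseteq B_{jl}.$$
Let $Y$ be the group induced on the first block by its stabilizer. By these inclusions, every element of $Y$ is induced by a product of two lines. So $Y$ has exponent $3n$. It has a bounded number of generators, hence bounded order by Theorem \ref{RBP}. Finally, $\hat G/C_{\hat G}(W)$ embeds in $Y\wr S_4$.
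\end{proof}

The blocks in (\ref{star}) account for the Chein loops \cite{Chein} and for Rajah's examples \cite{Rajah}.

\begin{Lem}\label{nonab}
If $W$ is a nonabelian chief factor of $\hat G$ inside $G$, then $|G:C_G(W)|$ is bounded.
\end{Lem}
\begin{proof}
By Lemma \ref{impr} we may assume that $W$ is simple. If $M(W)=1$, then all lines centralize $W$. Otherwise $W=\langle M(W),M(W)^\r\rangle$. If $R\ne1$ is a normal subloop of $M(W)$, then $R^\r$ acts trivially on $M(W)/R$. Hence so does $W$, and $R=M(W)$. Thus $M(W)$ is a simple loop.

The Paige loop over $\mathbb F_q$ contains $PSL_2(q)$. So by \cite{Lieb} and the classification of finite simple groups, there are finitely many finite simple Moufang loops of exponent $n$. By (\ref{dic}), $|W|$ is bounded.
\end{proof}

\begin{Lem}\label{ab}
If $V$ is an abelian chief factor of $\hat G$ inside $G$, then $X=G/C_G(V)$ has a nilpotent normal $S$-subgroup of bounded index.
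\end{Lem}
\begin{proof}
Let $V$ be a $p$-group. We replace it by an irreducible constituent over $\overline{\mathbb F}_p$; this does not change $X$. Suppose that an abelian normal $S$-subgroup of $X$ is not scalar. Then Lemma \ref{impr} applies to its weight spaces, and $|X|$ is bounded. So assume that all such subgroups are scalar.

Let $R=O_r(X)\neq 1$, so that $r\ne p$. If $R$ had class $c\ge3$, then $\gamma_{c-1}(R)$ would be abelian and noncentral. If $U=R/Z(R)$ had exponent $r^j$ with $j\ge2$, the same would hold for $R^{r^{j-1}}Z(R)$. Hence $U$ is an $\mathbb F_r$-space, on which the commutator gives a nondegenerate $\hat G$-invariant alternating form.

Let $a,b$ be lines of different colours, and let $s=ab$. We claim that
$$\dim U(1-a)(1-s)\le12.$$
For $y\in U(1-a)$ the span of $y,y^s$ is $\langle a,b\rangle$-invariant. It is isotropic, since $[g,a]$ commutes with $[g,a]^s$. If the claim fails, we can choose successively $y_1,\dots,y_5\in U(1-a)$ such that these spans are pairwise orthogonal and the vectors $y_j(1-s)$ are independent. On the sum $U_0$ of the spans, $1-s$ has rank at least 5. So $1-d$ has rank at least 3 there for each line $d$ of the point.

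The preimage of $U_0$ in $R$ is abelian. Its weights on $V$ are all the extensions of the character of $Z(R)$, because $R$ permutes these extensions transitively. Each of the three lines, and also $s$, fixes at most $1/8$ of the weights. So $\langle a,b\rangle$ has a regular orbit of weights. This contradicts triality, as in Lemma \ref{impr}, and proves the claim.

By duality, $(1-s)(1-a)$ also has rank at most 12 on $U$. Since
$$(1-s)(1-a)+(1-a)(1-s)s^{-1}=s(s-1),$$
the rank of $1-s$ is at most 24. The elements $\s\cdot\s\r$ and $x_i\s\cdot\s\r$ generate a subgroup $Y\supseteq G$ of index 2 in $\hat G$. Therefore $\dim[U,Y]\le24(m+1)$. If $r\nmid n$, then $M(R)=1$ and $X$ centralizes $R$.

Let $C$ be the intersection of the centralizers in $X$ of the spaces $[U,Y]$, for all $r$, and of the nonabelian chief factors of $X\rtimes S$ inside $X$. By Lemma \ref{nonab}, $|X:C|$ is bounded. The group $C$ is solvable and acts nilpotently on the Fitting subgroup of $X$. So its own Fitting subgroup is hypercentral, and $C$ is nilpotent.
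\end{proof}

{\it The proof of the theorem.} Take a chief series of $\hat G$ through $G$. Let $F$ be the intersection of the centralizers in $G$ of its factors inside $G$; this group is nilpotent. Let $K$ be the intersection of the centralizers of the nonabelian factors and the preimages of the subgroups given by Lemma \ref{ab}. Then $|G:K|$ is bounded and $K/F$ is nilpotent. \hfill$\Box$

\section{The case $p=2$}

Throughout this section $G$ is an $m$-generated group with triality, and the exponent $n$ of $M$ is a power of 2.

\subsection{The universal multiplicative envelope}

Let $k=\mathbb F_4=\mathbb F_2(\omega)$, and put $N_a=1+a\in k\hat G$ for a line $a$. On an elementary abelian $\hat G$-invariant 2-section of $G$, triality says that
\begin{equation}\label{TL}
N_aN_bN_a=N_a\quad\text{for lines $a,b$ of different colours.}
\end{equation}
Let $I$ be the ideal generated by all $g-1$, $g\in G$. Denote by $\U$ the $I$-adic completion of the quotient of $k\hat G$ by the relations (\ref{TL}).

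\begin{Th}\label{env}
The image of $I$ in $\U$ is nilpotent.
\end{Th}

Let $e_+,e_0,e_-$ be the idempotents of $k\langle\r\rangle$ belonging to the eigenvalues $\omega,1,\omega^2$. The involution $\s$ interchanges $e_+$ and $e_-$, and (\ref{TL}) gives $\s e_0=e_0$. Identifying $e_-$ with $e_+$ by means of $\s$, we write the elements of $\U$ as $3\times3$ matrices. The four corner entries lie in $R=e_+\U e_+$. The central entry lies in $e_0\U e_0$, and the other entries of the middle column and row lie in $e_+\U e_0$ and $e_0\U e_+$, respectively. In this notation $\r={\rm diag}(\omega,1,\omega^2)$, and $\s$ is the antidiagonal matrix of ones.

\begin{Lem}\label{coord}
For $w\in M$ there are unique $q\in R$, $\a\in e_+\U e_0$, $\b\in e_0\U e_+$ in the closure of $I$ such that, with $t=(1+q+q^2)^{-1}$,
$$N_{w\s}=\begin{pmatrix}t(1+q)\\ \b\\ t\end{pmatrix}\begin{pmatrix}1+q&\a&1\end{pmatrix}.$$
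Moreover, $\a\b=tq^2$ and
\begin{equation}\label{mat}
w=\begin{pmatrix}1+tq^2&t(1+q)\a&tq\\ \b&1+\b\a&\b(1+q)\\ tq(1+q)&t\a&1+tq^2\end{pmatrix}.
\end{equation}
\end{Lem}
\begin{proof}
For $b=\s\r,\s\r^2$ we have $N_b=(1,0,\l)^T(1,0,\l^2)$ with $\l=\omega,\omega^2$, respectively. So for $a=w\s$, relation (\ref{TL}) writes $N_a$ as a column times a row. Since $a\equiv\s\pmod I$, we may normalize this product to the form $(u_1,\b,u_3)^T(1+q,\a,1)$. The relations $N_bN_aN_b=N_b$ give $(u_1+\l^2u_3)(1+q+\l)=1$ for both values of $\l$. Hence $u_3=t$ and $u_1=t(1+q)$. The remaining formulas follow from $N_a^2=0$ and $w=(1+N_a)\s$.
\end{proof}

We call $(q,\a,\b)=(q_w,\a_w,\b_w)$ the {\it coordinates} of $w$. To find the coordinates belonging to a line $(w\s)^g$, one multiplies the row by $g$, multiplies the column by $g^{-1}$, and normalizes. For example, $w^2\s=\s^{w\s}$ has the row $(1,0,1)+tq(1+q,\a,1)$, and we get
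\begin{equation}\label{sq}
q_{w^2}=(1+tq)^{-1}tq^2,\quad \a_{w^2}=(1+tq)^{-1}tq\a,\quad \b_{w^2}=\b q(1+tq).
\end{equation}

\subsection{The filtration}

For every subset of $\{x_1,\dots,x_m\}$ fix a loop product of its elements, and let $Z$ be the family of these products. We assign the following weights:
$$\a_{x_i},\ \b_{x_i}:\ 2,\qquad\quad q_{x_i}:\ 4,\qquad\quad q_{z^2}\ (z\in Z):\ 9.$$
Let $F_d$ be the closed span of the products of these elements, and of elements of $kS$, that have total weight at least $d$. By (\ref{mat}), $F_0=\U$ and $I\subseteq F_1$. Also $\bigcap F_d=0$. Note that $q_{z^2}$ would have weight 8 by (\ref{sq}); the extra unit is essential.

We say that a triple $(q,\a,\b)$ has {\it level} at least $d$ if $q\in F_d$ and $\a,\b\in F_{d-3}$. For $d\ge9$, let $M_d$ be the set of $w\in M$ whose coordinates have level at least $d$. For $w\in M_d$, a bar denotes the images of $q_w,\a_w,\b_w$ in $\gr\U$, taken in degrees $d,d-3,d-3$. For $z\in Z$ the images are taken in degrees $4,2,2$; the next lemma shows that this makes sense.

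\begin{Lem}\label{add}
{\rm (a)} If $w,y$ have coordinates in $F_4,F_2,F_2$, then so does $w\cdot y$. In these degrees $\a$ and $\b$ are additive, and $q_{w\cdot y}\equiv q_w+q_y+\a_y\b_w$.

{\rm (b)} If $z\in Z$, then $\bar q_z^{\,2}=0$ and $z^2\in M_9$, with $\bar\a_{z^2}=\bar q_z\bar\a_z$ and $\bar\b_{z^2}=\bar\b_z\bar q_z$.

{\rm (c)} If $w\in M_d$ and $y\in M_e$, then the coordinates of $w\cdot y$ differ from the sum of the coordinates of $w$ and $y$ by a triple of level at least $d+e-6$. In particular, $M_d$ is a subloop.
\end{Lem}
\begin{proof}
The line of $w\cdot y$ is $(y\s)^{w^\r}$. In (a), its row $(1+q_y,\a_y,1)w^\r$ is, modulo $F_5$,
$$(1+q_y+\omega^2q_w+\omega\a_y\b_w,\ \ \a_w+\a_y,\ \ 1+\omega q_w+\omega^2\a_y\b_w).$$
This gives the formulas for $q$ and $\a$, and the column gives the one for $\b$. Part (b) follows from (\ref{sq}).

In general, the coordinates of $w\cdot y$ are fixed power series in those of $w$ and $y$. Since $w\cdot1=w$ and $1\cdot y=y$, the difference in (c) is a sum of monomials that involve both $w$ and $y$. A monomial in $R$ is a product of factors $q$ and $\a\b$. A factor $\a\b$ has degree at least the sum of the two levels minus 6, and this exceeds each of the two levels. The other monomials have one more factor, $\a$ on the right or $\b$ on the left. The estimate follows.
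\end{proof}

An element $g\in C_G(\s)$ has the form
$$g=\begin{pmatrix}g_1&\a_g&g_2\\ \b_g&g_0&\b_g\\ g_2&\a_g&g_1\end{pmatrix}.$$
Put $g_*=g_1+g_2$. The maps $g\mapsto g_*$ and $g\mapsto g_0$ are homomorphisms. For $e\ge4$, we say that $g$ has {\it depth} $e$ if $g-1\in F_{e-3}$ and $g_*-1,\ g_0-1\in F_e$. We then write $\bar g_*,\bar g_0$ for the images of the last two elements in degree $e$.

\begin{Lem}\label{conj}
Let $w\in M_d$, let $g$ have depth $e$, and define $u\in M$ by $w\cdot u=w^g$. Then $u\in M_{d+e}$ and $\bar q_u=[\bar q_w,\bar g_*]$. If $g-1\in F_{e-2}$, then also
$$\bar\a_u=\bar g_*\bar\a_w+\bar\a_w\bar g_0,\qquad \bar\b_u=\bar g_0\bar\b_w+\bar\b_w\bar g_*.$$
\end{Lem}
\begin{proof}
Let $(q,\a,\b)$ be the coordinates of $w$, and put $h=g_*+\a\b_g+qg_2$. Transforming the row and the column, we find the coordinates of $w^g$:
$$h^{-1}qg_*,\qquad h^{-1}(\a g_0+q\a_g),\qquad (\b_{g^{-1}}tq+g_0^{-1}\b)h.$$
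Since $d>6$, we have $h\equiv g_*\pmod{F_{e+1}}$. So these coordinates differ from $(q,\a,\b)$ by a triple of level at least $d+e$, whose leading terms are as stated. In particular, $w^g$ and $u$ lie in $M_d$. By Lemma \ref{add}(c), this difference has the same level and the same leading terms as the coordinates of $u$.
\end{proof}

The formula $T_y=(y^2)^\r y$ and (\ref{mat}) provide two kinds of such elements $g$.
\begin{itemize}
\item For $z\in Z$ we have $T_z\equiv z\pmod{F_6}$. So $g=T_z$ has depth 4, with $g-1\in F_2$, $\bar g_*=\bar q_z$ and $\bar g_0=\bar\b_z\bar\a_z$.
\item For $y\in M_e$ we have $y^2-1=(y-1)^2\in F_{2e-6}\subseteq F_{e+1}$. So $g=T_y$ has depth $e$, with $\bar g_*=\bar q_y$.
\end{itemize}

\subsection{The associative part}

Put $\mathfrak a_d=\{\bar q_w\mid w\in M_d\}$ and $\mathfrak a=\bigoplus_{d\ge9}\mathfrak a_d\subseteq\gr R$. By Lemmas \ref{add} and \ref{conj}, $\mathfrak a$ is a Lie algebra over $\mathbb F_2$, and it is normalized by all $\bar q_z$, $z\in Z$.

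\begin{Lem}\label{asspart}
Every finite subset of $\mathfrak a$ generates a nilpotent subalgebra of $\gr R$.
\end{Lem}
\begin{proof}
Put $\varphi(w)=(T_w)_*-1$. Then $\varphi(w)^n=0$ for all $w\in M$. Hence $a^n=0$ for every homogeneous $a\in\mathfrak a$.

Now take $w_i\in M_{d_i}$, $i=1,\dots,n$. For $J\subseteq\{1,\dots,n\}$, let $w_J$ be the left-normed loop product of the $w_i$, $i\in J$, in increasing order. Define $\psi$ by $\varphi(w_J)=\sum_{\emptyset\ne K\subseteq J}\psi(K)$. Then $\psi(\{i\})=\varphi(w_i)\in F_{d_i}$.

The element $T_{w_J}$ is obtained from a fixed group word in the $S$-conjugates of the $w_i$ by setting $w_i=1$ for $i\notin J$. Each letter of this word involving $w_i$ lies in $1+F_{d_i-3}$. Expanding the word, we see that $\psi(K)$ has degree at least $\sum_{i\in K}(d_i-3)$.

Summing the equalities $\varphi(w_J)^n=0$ over all $J$, we obtain
$$\sum\psi(K_1)\cdots\psi(K_n)=0,$$
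where the nonempty sets $K_j$ run over all sequences that cover $\{1,\dots,n\}$. Put $x=\sum(|K_j|-1)$. There are $x$ repeated occurrences of indices, and each contributes at least 9 to the degree. The sets with $|K_j|\ge2$ have total size at most $2x$. So the corresponding term has degree at least $\sum d_i+9x-6x$. Therefore only the terms with $x=0$ survive in degree $\sum d_i$, and
$$\sum_{\pi\in S_n}a_{\pi1}\cdots a_{\pi n}=0\quad\text{for all } a_1,\dots,a_n\in\mathfrak a.$$
Linearizing the formula $(\ad a)^n=\ad a^n$, we conclude that $\mathfrak a$ satisfies the linearized Engel identity. By Theorem \ref{Zel}, finitely many homogeneous elements of $\mathfrak a$ generate a finite dimensional Lie algebra. It is spanned by nilpotent homogeneous elements, so its associative envelope in $\gr R$ is finite dimensional and nilpotent.
\end{proof}

\subsection{The Jordan part}

\begin{Lem}\label{jord}
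The elements $\bar q_z$, $z\in Z$, generate a finite dimensional subalgebra of $\gr R$.
\end{Lem}
\begin{proof}
We work in $\gr\U$ and omit the bars. Let $H'$ be the $k$-span of the pairs $(\a_w,\b_w)$, where $w\in M_d$ and $d\ge9$. Let $H$ be the span of $H'$ and the pairs $z=(\a_z,\b_z)$, $z\in Z$. For $y,v\in H$ put $P(y,v)=\a_y\b_v$ and
$$y^+=\begin{pmatrix}0&\a_y&0\\0&0&\b_y\\0&0&0\end{pmatrix},\qquad
y^-=\begin{pmatrix}0&0&0\\ \b_y&0&0\\0&\a_y&0\end{pmatrix}.$$

{\it Step 1: the operations on $H$.} Let $y,v$ be pairs coming from elements of the loop, which we denote by the same letters. By (\ref{mat}), the leading term of $y-1$ is $y^++y^-$. Hence the term of $c(y,v)-1$ in the sum of the two degrees is
$$[y^+,v^+]+[y^-,v^-]+\omega[y^+,v^-]+\omega^2[y^-,v^+].$$
It commutes with $\s$, which gives $P(y,v)=P(v,y)$. Also $P(y,y)=0$, by the relation $\a\b=tq^2$. So $[H^+,H^+]=0=[H^-,H^-]$, and the term above equals
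$$D(y,v)=[y^+,v^-]=[v^+,y^-]={\rm diag}\bigl(P(y,v),\ \b_y\a_v+\b_v\a_y,\ P(y,v)\bigr).$$
Apply Lemma \ref{conj} with $g=c(y,v)$ and with $g=T_z$. We find that for $w\in H'$, $y,v\in H$ and $z\in Z$, the space $H'$ contains the pairs $(w,y,v)$ and $Q_zw$ defined by
$$(w,y,v)^\pm=[D(y,v),w^\pm],$$
$$Q_zw=\bigl(q_z\a_w+P(z,w)\a_z,\ \ \b_wq_z+\b_zP(z,w)\bigr).$$
The first component of $(w,y,v)$ is $P(y,v)\a_w+P(w,y)\a_v+P(w,v)\a_y$, and the second is similar. So this product is symmetric in its arguments. It follows that
$$\L=H'^++H'^-+D(H',H)$$
is a Lie algebra, normalized by all $z^\pm$ and by $\s$.

By Lemma \ref{add}(b), $H'$ contains $u_z=(q_z\a_z,\b_zq_z)$. The equality $P(u_z,y)=P(y,u_z)$ means that
\begin{equation}\label{comm}
q_zP(z,y)=P(z,y)q_z\qquad(y\in H).
\end{equation}

{\it Step 2: automorphisms.} For $\l\in k$, put $E=1+\l z^++\l^2z^{(2)}$, where the only nonzero entry of $z^{(2)}$ is $q_z$ in position $(1,3)$. Then $E^2=1$, and $E$ commutes with $H^+$. For $w\in H'$ and $y\in H$, matrix multiplication gives
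$$Ew^-E=w^-+\l D(z,w)+\l^2(Q_zw)^+;$$
the coefficient of $\l^3$ vanishes by (\ref{comm}). Taking the commutator with $y^+$, we get
\begin{equation}\label{ED}
ED(y,w)E=D(y,w)+\l(w,y,z)^+.
\end{equation}
Thus conjugation by $E$ preserves $\L$. On $\L$ it is a polynomial in $\l$ of degree at most 2 with linear term $\ad z^+$.

Let $\mathfrak s$ be the span of the sandwiches of $\L$. It is invariant under all the $E$, and hence under $\ad z^+$, since $|k|=4$. Conjugating by $\s$, we get invariance under $\ad z^-$. For a sandwich $s$, conjugation by $1+s$ acts on $\L$ as $1+\ad s$. Therefore $\mathfrak s$ is a Lie subalgebra.

{\it Step 3: $u^+$ is a sandwich for $u=u_z$.} We have $(u^+)^2=0$ and $u^+H^+u^+=0$. The possibly nonzero entries of $u^+w^-u^+$ are
$$q_zP(z,w)q_z\a_z\quad\text{and}\quad \b_zq_zP(z,w)q_z.$$
The only possibly nonzero entry of $u^+D(w,y)u^+$ is $q_z[P(z,w),P(z,y)]q_z$. All three vanish, by (\ref{comm}) and $q_z^2=0$.

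{\it Step 4.} Let $\mathfrak j\subseteq\gr R$ consist of the $(1,1)$-entries of the elements of $\mathfrak s\cap D(H',H)$. This is a Lie algebra. By Lemma \ref{sand}, each of its finite subsets generates a nilpotent associative algebra. By Steps 2 and 3, it contains $P(u_z,y)$ for all $y,z\in Z$.

Let $X={\rm diag}(P,X_0,P)\in\mathfrak s\cap D(H',H)$. The coefficient of $\l^2$ in (\ref{ED}) is zero, so $[q_z,P]=\a_zX_0\b_z$. The right side is the $(1,1)$-entry of $[[X,z^+],z^-]\in\mathfrak s$. Hence $[q_z,\mathfrak j]\subseteq\mathfrak j$.

Finally, let $y,z\in Z$ and $P=P(y,z)$. By Lemma \ref{add}(a), the element $y+z\in Z$ belonging to the symmetric difference of the two subsets has the pair $y+z$, and $q_{y+z}=q_y+q_z+P$. From $q_{y+z}^2=0$ and (\ref{comm}) we obtain
$$[q_y,q_z]=P^2=P(u_{y+z},z)+P(u_y,z)+P(u_z,y)\in\mathfrak j.$$
So the Lie algebra generated by the $q_z$ has its derived algebra in $\mathfrak j$. Since $q_z^2=0$, Lemma \ref{elim} applies.
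\end{proof}

{\it The proof of Theorem \ref{env}.} The algebra $\gr R$ is generated by the $\bar q_{x_i}$, the $\bar\a_{x_i}\bar\b_{x_j}$, and the $\bar q_{z^2}$. By Lemma \ref{add}(a) and Step 1 above, it is therefore generated by the $\bar q_z$ and $\bar q_{z^2}$, $z\in Z$. In the Lie algebra generated by these elements, the ideal generated by the $\bar q_{z^2}$ lies in $k\mathfrak a$. Modulo this ideal, the Lie algebra is spanned by finitely many nilpotent homogeneous elements, by Lemma \ref{jord}.

Lemmas \ref{asspart} and \ref{elim} now give $\dim\gr R<\infty$. Every entry of a product of generators is a product in $R$ with at most one more factor on each side. So $\dim\gr\U<\infty$, and $F_d=0$ for large $d$. \hfill$\Box$

\begin{Th}\label{p2}
If, in addition, $G$ is residually a finite $2$-group, then $G$ is finite.
\end{Th}
\begin{proof}
Let $G_j$ be the Zassenhaus filtration of $G$, and let $I^N=0$ in $\U$. The section $G_{N+1}/G_{2N+2}$ is elementary abelian, and after extension of scalars it is a $\U$-module. Hence all commutators of weight $2N+1$ lie in $G_{2N+2}$. So in the restricted Lie algebra $L=\bigoplus G_j/G_{j+1}$, the Lie subalgebra $\mathfrak l$ generated by $G/G_2$ is finite dimensional.

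The space $\mathfrak n=\mathfrak l(1+\r)$ contains $G/G_2$, and $\mathfrak n+[\mathfrak n,\mathfrak n]$ is an ideal of $\mathfrak l$. So $\mathfrak l=\mathfrak n+[\mathfrak n,\mathfrak n]$. Also $\mathfrak n$ is spanned by the $S$-conjugates of $\mathfrak n(1+\s)$. Thus $\mathfrak l$ is spanned by the leading terms of elements of the groups $\langle w,y,w^\r,y^\r\rangle$, where $w,y\in M$. These groups are finite by Theorem \ref{RBP} and (\ref{dic}).

Therefore $\mathfrak l$ has a basis of homogeneous elements that are nilpotent under the 2-map. Their iterated squares span $L$. So $\dim L<\infty$, and $G$ is finite.
\end{proof}

\section{The case $p=3$}

\begin{Th}\label{p3}
Let $G$ be an $m$-generated group with triality which is residually a finite $3$-group. If $M$ has exponent $3^k$, then $G$ is finite.
\end{Th}

Let $\gamma_j$ be the lower central series of $G$, and put $L=\bigoplus\gamma_j/\gamma_{j+1}\gamma_j^3$. The factors $\gamma_j/\gamma_{j+1}$ are finite 3-groups, so it suffices to prove that $\dim L<\infty$.

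\subsection{Linearized identities}

We call a Lie $\mathbb F_3$-algebra $\L$ with an action of $S$ {\it admissible} if it satisfies all multilinear identities of $L$, with operators from $S$ allowed. Let $\mathcal E=\mathbb F_3[e_1,e_2,\dots]/(e_1^2,e_2^2,\dots)$. Let $\Gamma$ be the group generated in $U(\L)\otimes\mathcal E$ by the elements $1+fu$, where $u\in\L$ and $f\ne1$ is a monomial. The following is a form of Higman's linearization process \cite{VL}.

\begin{Lem}\label{hig}
If $\L$ is admissible, then $\Gamma$ satisfies all laws of the $S$-group $G$.
\end{Lem}
\begin{proof}
Products of new variables can be substituted in a law. So it suffices to check a law $w(g_1,\dots,g_r)$ on elements $g_i=1+f_iu_i$. Let $\delta_i$ be the substitution $g_i=1$. Replacing $w$ successively by $w(w\delta_i)^{-1}$ and using induction on $r$, we may assume that $w\delta_i=1$ for all $i$. By Higman's lemma, $w$ is then a product of commutators, each of which involves all the variables. Discarding those with a repeated variable, we obtain a multilinear identity $h$ of $L$. The value of $w$ in $\Gamma$ is $1+f_1\cdots f_rh(u_1,\dots,u_r)=1$.
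\end{proof}

Let $\L$ be admissible and $H=\L(1-\s)$. Then $1+e_ix\in M(\Gamma)$ for $x\in H$. Write $x_1=x$, $x_2=x^\r$, $x_3=x^{\r^2}$, so that $x_1+x_2+x_3=0$. Since $c(w,y)$ commutes with $\s$, we have $[x_2,y_3]=[x_3,y_2]$. Denote this element by $C_1(x,y)$, and put $C_2=C_1^\r$, $C_3=C_1^{\r^2}$. Define two operations on $H$:
$$xy=C_3(x,y)-C_2(x,y),\qquad (x,y,z)=A_{x,y}z=[C_1(x,y),z].$$
Both are skew-symmetric in $x,y$. Linearizing the law $[c(w,y),w]=1$ shows that $(x,y,z)$ is alternating. From $C_1=C_2-(xy)_3=C_3+(xy)_2$ we obtain
\begin{equation}\label{C}
\begin{aligned}
[C_1(x,y),z_2]&=(x,y,z)_2-C_1(xy,z),\\
[C_1(x,y),z_3]&=(x,y,z)_3+C_1(xy,z).
\end{aligned}
\end{equation}
Consequently, if $X\subseteq H$ generates the subalgebra $H^0$ of $H$ under the two operations, then $X\cup X^\r$ generates the Lie algebra $H^0_1+H^0_2+C_1(H^0,H^0)$.

By (\ref{C}), the Jacobi identity for $x_2,y_3,z_2$ reads
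$$C_1(xy,z)+C_1(yz,x)+C_1(zx,y)=2(x,y,z)_2-2(x,y,z)_3.$$
Subtracting its $\r$-conjugate from its $\r^2$-conjugate gives $(xy)z+(yz)x+(zx)y=6(x,y,z)=0$. So $H$ is a Lie algebra under the product $xy$. Taking the bracket with $v\in H$ instead gives
\begin{equation}\label{B}
2(x,y,z)v=(xy,z,v)+(yz,x,v)+(zx,y,v).
\end{equation}

The next lemma corresponds to the identity $((c,a,b),a,b)=[a,b](c,a,b)$ of alternative algebras, which is used throughout \cite{ShT}.

\begin{Lem}\label{cml}
Consider the two multilinear identities which say that $A_{x,y}$ is a derivation of the triple product and that $A_{x,y}^2=0$. They hold in $H$ modulo multilinear monomials containing a binary product.
\end{Lem}
\begin{proof}
Suppose first that $\r$ acts trivially on $\L$. Then $(x,y,z)=[[x,y],z]$, and the first identity follows from the Jacobi identity. By (\ref{prod}), the loop $M(\Gamma)$ is commutative, and it has exponent 3. By the Bruck--Slaby theorem \cite{Bruck}, any three of its elements $w,y,v$ generate a subloop of class at most 2. The element $c=c(w,y)$ acts on this subloop as an inner mapping. Hence $v^{-1}\cdot v^c=[v,c]^v$ is central in it and commutes with $c$. Linearizing in $w$ and $y$, we obtain the second identity exactly.

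In general, take for $X$ a set of five elements $u(1-\s)$, where the $u$ freely generate an admissible algebra. Let $J\subseteq H^0$ be the span of the monomials containing a binary product. By (\ref{C}), the space
$$J_1+J_2+C_1(J,H^0)+\{h_2-h_3\mid h\in H^0\}$$
is an $S$-invariant ideal of the Lie algebra generated by $X\cup X^\r$. The automorphism $\r$ acts trivially on the quotient. Applying $1-\s$ shows that this ideal meets $H^0$ in $J$. So both identities hold modulo $J$, and it remains to take multilinear components.
\end{proof}

\subsection{Triple systems}

\begin{Lem}\label{triple}
Let $T$ be a graded alternating triple system over $\mathbb F_3$, generated by finitely many homogeneous elements of positive degree. If each $A_{x,y}$ is a derivation with square zero, then $\dim T<\infty$.
\end{Lem}
\begin{proof}
Let $\mathfrak d$ be the Lie algebra spanned by the $A_{x,y}$. Fix $x$ and put $t_a=A_{x,a}$. The $t_a$ anticommute, and $t_{t_ab}=[t_a,t_b]=2t_at_b$. This operator both commutes and anticommutes with $t_c$. So $t_at_bt_c=0$.

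We show that $s=t_u$, where $u=t_ab$, is a sandwich of $\mathfrak d$. Clearly $s^2=0$. For $\delta=A_{c,d}$ we have
$$s\delta s=s[\delta,s]=s(A_{\delta x,u}+t_{\delta u})=A_{u,x}A_{u,\delta x}.$$
The expression $A_{u,p}A_{u,q}r$ is alternating in $p,q,r$. Hence $s\delta sv=\pm A_{u,v}s(\delta x)$. This is zero, because $\delta x=t_cd$.

Modulo the span of these sandwiches, $A_{(a,b,c),d}$ is alternating in all four arguments. So $[A_{a,b},A_{c,d}]\equiv2A_{(a,b,c),d}$. The right side is symmetric under the exchange of the two pairs, and the left side is skew. Therefore $[\mathfrak d,\mathfrak d]$ lies in the span of the sandwiches.

By the derivation property, $A_{(a,b,c),d}$ is a quadratic polynomial in the operators $A$ with subscripts from $a,b,c,d$. So the associative algebra generated by $\mathfrak d$ is generated by the $A_{x,y}$ with $x,y$ among the generators of $T$. By Lemmas \ref{sand} and \ref{elim}, it is finite dimensional. Hence so is $T$.
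\end{proof}

{\it The proof of Theorem \ref{p3}.} Take $\L=L$. Then $H$ is generated under the two operations by the images $X$ of the generators of $M$, and it suffices to show that $\dim H<\infty$.

By (\ref{prod}), the loop commutator of $w$ and $y$ is congruent to
$$[y,w]\,[w,y^\r]^{-1}[y,w^\r]$$
modulo longer commutators involving both elements. So its leading term is, up to sign, the binary product in $H$. By Theorem \ref{RBP}, the 2-generated subloops of $M$ are groups of bounded nilpotency class. Thus $M$ satisfies an Engel law. Applied in $G$, this law shows that the homogeneous elements of the Lie algebra $H$ are ad-nilpotent. Applied in $\Gamma$ to a loop product of elements $1+e_ix$, it gives the linearized Engel identity in $H$. By Theorem \ref{Zel}, only finitely many binary monomials in $X$ are nonzero.

Filter $H$ by the number of binary products in a monomial in $X$. The associated graded algebra $\bar H$ has the same dimension as $H$ and satisfies (\ref{B}). By (\ref{B}) and induction on the degree, $\bar H$ is generated as a triple system by the binary monomials in $X$. By Lemma \ref{cml}, it satisfies the hypotheses of Lemma \ref{triple}. Hence $\dim H<\infty$. \hfill$\Box$

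\section{The case of arbitrary exponent}

\begin{Lem}\label{ext}
Let $G$ be an $m$-generated group with triality, and let $M$ have exponent $n$. If $G$ has a normal $S$-subgroup $N$ of finite index which is residually finite nilpotent, then $G$ is finite.
\end{Lem}
\begin{proof}
Let $G_0$ be generated by finitely many elements of $M(N)$ and their $S$-conjugates. Then $G_0$ embeds in the product, over the primes $p\mid n$, of its largest quotients that are residually finite $p$-groups. These quotients are finite: by Theorem \ref{p2} for $p=2$, by Theorem \ref{p3} for $p=3$, and by Theorem \ref{thGSZ} and (\ref{dic}) for $p>3$.

Hence the normal subgroup $[N,\s]=\langle M(N)\rangle$ of $N$ is locally finite. It lies in the locally finite radical $R$ of $N$, which is normal in $\hat G$. The loop $M(G/R)\cong M(G/N)$ is finite, so $G/R$ is finite by (\ref{dic}). Thus $R$ is finitely generated, and therefore finite.
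\end{proof}

\begin{Th}\label{main}
For all positive integers $m$ and $n$ there is a number $f(m,n)$ such that every finite $m$-generated Moufang loop of exponent $n$ has order at most $f(m,n)$.
\end{Th}
\begin{proof}
Let $G^{(j)}$ run over the finite $m$-generated groups with triality whose loops have exponent $n$, each with a choice of generators. Let $G\le\prod G^{(j)}$ be the $m$-generated group with triality defined by the diagonal generators. It maps onto every $G^{(j)}$, so it suffices to show that $G$ is finite.

Take $F^{(j)}\le K^{(j)}$ as in Theorem \ref{red}. Put $F=G\cap\prod F^{(j)}$ and $K=G\cap\prod K^{(j)}$. The group $G/K$ is a finitely generated subdirect product of groups of bounded order, so it is finite. The groups $K/F$ and $F$ are residually finite nilpotent. By Lemma \ref{ext}, first $G/F$ and then $G$ is finite.
\end{proof}

\begin{Cor}
A residually finite Moufang loop of finite exponent is locally finite.
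\end{Cor}

\begin{Rem}
Residual finiteness is used throughout. In particular, the proof does not decide whether all finitely generated Moufang loops of exponent $4$ or $6$ are finite.
\end{Rem}

\end{document}
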